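\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pres}{\mathsf{Pres}}
\newcommand{\Lim}{\mathsf{Lim}}
\newcommand{\Colim}{\mathsf{Colim}}
\newcommand{\Blim}{\mathsf{Blim}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\ff}{\mathbf f}
\newcommand{\rr}{\mathbf r}
\newcommand{\gi}{\mathbf g}
\newcommand{\hh}{\mathbf h}
\newcommand{\pp}{\mathbf p}
\newcommand{\ti}{\mathbf t}

\title{The tower of boundary limits and Plotkin's problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mikhailov described the $n$th dimension quotient as a boundary limit for
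every finite $n$. We extend the description to $n=\omega$ and show that
the tower of boundary limits is uniformly pro-trivial. This solves
Plotkin's two problems on dimension series, for groups and for Lie rings.
For every group $G$ we obtain $D_m(G)\subseteq\gamma_{c+1}(G)$ whenever
$c\geq2$ and $m\geq4c^2\log_2c$. We also show that the exponent of the
$n$th dimension quotient divides $\lcm(1,\dots,n-1)$.
\end{abstract}

\section{Introduction}

For a group $G$, write $\gi$ for the augmentation ideal of $\Z[G]$. We
compare the lower central series $\gamma_n(G)$ with the dimension series
\[
 D_n(G)=G\cap(1+\gi^n),
\]
including their first infinite terms
\[
 \gamma_\omega(G)=\bigcap_{n\geq1}\gamma_n(G),\qquad
 D_\omega(G)=\bigcap_{n\geq1}D_n(G).
\]
One always has $\gamma_n(G)\subseteq D_n(G)$. The two series agree for
free groups, by a theorem of Magnus, and Rips \cite{Rips1972} found the
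first group for which they differ. Sjogren \cite{Sjogren1979} bounded the
exponent of $D_n(G)/\gamma_n(G)$ in terms of $n$. Conversely, every abelian
group of bounded exponent embeds in some dimension quotient
\cite{BartholdiMikhailov2023}. General references are
\cite{Passi1979,MikhailovPassi2009}.

In 1973 Plotkin \cite{Plotkin1973} posed two problems on how far the series
can drift apart.
\begin{itemize}
\item[(P1)] Does $D_\omega(G)=\gamma_\omega(G)$ hold for all groups?
\item[(P2)] Given $c$, is there an $m$ such that $D_m(G)=1$ for all
nilpotent groups $G$ of class at most $c$?
\end{itemize}
For finitely generated groups, (P1) follows easily from the residual
finiteness of their nilpotent quotients. For a finitely generated
metabelian group the two series agree from some point on, which depends on
the group \cite{GuptaHalesPassi1984}. The closest earlier work is that of
Ionin, Mikhailov and Petrov \cite{IMP2026}. They solve the analogues of
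both problems for metabelian Lie rings, and record that the problems are
open for groups and for general Lie rings.

These questions fit into the theory of limits over presentations. Let
$\Pres(G)$ be the category of epimorphisms $F\to G$ with $F$ free, the
morphisms being homomorphisms over $G$. We write $R$ for the kernel and
$R'=[R,R]$. For a group-valued functor $Q$ on $\Pres(G)$, the composite
$\Lim\ Q\to Q(F,R)\to\Colim\ Q$ is the same for all presentations. Its
image is the boundary limit $\Blim\ Q$, introduced in
\cite{Mikhailov2024}. Put
\[
 B_n(G)=\Blim_{\Pres(G)}\ \frac{F}{R'\gamma_n(F)}
 \qquad(1\leq n\leq\omega).
\]
Mikhailov \cite{Mikhailov2026} proved that, for finite $n$, the maps
$F\to G$ identify the colimit of this functor with $G/\gamma_n(G)$, and
that under this identification
\begin{equation}\label{eq:finite}
 B_n(G)=D_n(G)/\gamma_n(G).
\end{equation}
The projections between the functors make the groups $B_n(G)$ into a
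tower, in which $B_m(G)\to B_n(G)$ is induced by
$G/\gamma_m(G)\to G/\gamma_n(G)$. We extend \eqref{eq:finite} to
$n=\omega$, where it turns out to be equivalent to (P1), and we bound both
the maps and the terms of the tower. Let $b_c=\lcm(1,\dots,c)$.

\vspace{.3cm}
\noindent{\bf Main Theorem.} {\it Let $G$ be any group.
\begin{itemize}
\item[\rm(i)] For every $1\leq n\leq\omega$ there is a natural isomorphism
\[
 \Blim_{\Pres(G)}\ \frac{F}{R'\gamma_n(F)}\cong\frac{D_n(G)}{\gamma_n(G)}.
\]
For $n=\omega$ both sides are trivial, so that
$D_\omega(G)=\gamma_\omega(G)$.
\item[\rm(ii)] For integers $c\geq2$ and $m\geq4c^2\log_2c$, the map
$B_m(G)\to B_{c+1}(G)$ is trivial. Equivalently,
\[
 D_m(G)\subseteq\gamma_{c+1}(G).
\]
\item[\rm(iii)] For every $c\geq1$, the exponent of $B_{c+1}(G)$ divides
$b_c$.
\end{itemize}}
\vspace{.2cm}

Thus (P1) and (P2) have affirmative answers. The dimension series and the
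lower central series define the same topology on every group, and every
nilpotent group embeds in the adjoint group of a nilpotent ring, namely
$\gi/\gi^m$. In (iii) we have $b_c=e^{c+o(c)}$, whereas Sjogren's bound
grows faster than any exponential.

We do not determine the least possible $m$ in (ii). In particular, the
question whether $D_5(G)\subseteq\gamma_4(G)$ always holds (see
\cite{IMP2026}) is not settled here.

The starting point of the proof is that the logarithm on a free nilpotent
group is a polynomial map which respects relations up to a small
denominator. We remove the denominator at the cost of raising the degree.
For groups this is done in Section~2, using integer-valued polynomials that
are $p$-adically close to the identity and have small derivative. Section~3
proves all three statements for Lie rings, by a different method and with a
larger bound in (ii).

\section{Proof of the main Theorem}

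The finite case of (i) is \eqref{eq:finite}, which we quote. The main work
is in (ii). We reduce it to finite $p$-groups and construct a polynomial
map, in the sense of Passi \cite{Passi1979}, whose degree depends on
neither the rank nor the exponent of the group.

We first compute the boundary limit at $\omega$, with the comparison
morphisms used in \cite[Lemma~1]{Mikhailov2026}.

\begin{lemma}\label{lem:omega}
For every group $G$, one has $B_\omega(G)=1$.
\end{lemma}

\begin{proof}
Since $\gamma_\omega(F)=1$, the functor in question is $F/R'$. Let $vR'$ be
the value at $(F,R)$ of an element of its limit. Put $S=\ker(F*F\to G)$.
The two copies of $v$ in $F*F$ agree modulo $S'$. The two splittings
$g\mapsto(0,g)$ and $g\mapsto(g-1,g)$ of $\gi\rtimes G\to G$ define a
homomorphism $F*F\to\gi\rtimes G$. It maps $S$ into the abelian group
$\gi$, so it kills $S'$. Hence the image $g$ of $v$ in $G$ satisfies
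$g-1=0$, that is, $v\in R$.

The presentation $F*\langle z\rangle\to G$, $z\mapsto1$, now has two
morphisms to $(F,R)$ which fix $F$, given by $z\mapsto v$ and $z\mapsto1$.
Therefore $v$ is trivial in the colimit.
\end{proof}

Fix $c\geq1$. The augmentation ideals of groups $F,H,P$ are denoted by
$\ff,\hh,\pp$, and $\rr=\ker(\Z[F]\to\Z[F/R])$. A map from $F$ to an
abelian group is always extended additively to $\Z[F]$. It has
\emph{degree at most $d$} if it vanishes on $\ff^{d+1}$. The diagonal
$y\mapsto y\otimes\dots\otimes y$ is a ring homomorphism
$\Z[F]\to\Z[F]^{\otimes k}$, and it maps
\begin{equation}\label{eq:diagonal}
 \ff^n\longrightarrow
 \sum_{n_1+\dots+n_k=n}\ff^{n_1}\otimes\dots\otimes\ff^{n_k}.
\end{equation}
It follows that a product of functions $F\to\Q$ of degrees at most $d$ and
$d'$ has degree at most $d+d'$.

For a free group $F$ with basis $X$, put $A_F=\Z[F]/\ff^{c+1}$, and denote
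images in $A_F$ by bars. We use the following facts from the theory of
Magnus and Witt \cite[Chapter~5]{MKS}, \cite{Reutenauer1993}. The ring
$A_F$ is the free associative ring on the elements $x-1$, $x\in X$,
truncated above degree $c$. The kernel of $y\mapsto\bar y$ on $F$ is
$\gamma_{c+1}(F)$. Every homogeneous Lie polynomial over $\Z$ of degree
$k\leq c$ is the degree $k$ term of $\bar y$ for some $y\in\gamma_k(F)$.
Finally, a Lie polynomial over $\Q$ whose associative expansion has integer
coefficients is a Lie polynomial over $\Z$.

\begin{lemma}\label{lem:log}
Let $q$ divide $b_c$. If $v\in F\cap(1+q\rr+\ff^{c+1})$, then
\[
 v^{b_c/q}\in R\gamma_{c+1}(F).
\]
\end{lemma}

\begin{proof}
Consider the map
\[
 \log\colon F\longrightarrow A_F\otimes\Q,\qquad
 \log y=\sum_{k=1}^c\frac{(-1)^{k-1}}{k}(\bar y-1)^k.
\]
By \eqref{eq:diagonal}, each map $y\mapsto\bar y^{\,k}$, $k\geq0$, has
degree at most $c$. Hence so has $\log$. Write
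\[
 v-1\equiv q\sum_{i=1}^s n_iy_i(r_i-1)\pmod{\ff^{c+1}},
 \qquad n_i\in\Z,\ y_i\in F,\ r_i\in R.
\]
Applying the additive extension of $\log$ gives
\begin{equation}\label{eq:log-v}
 \log v=q\sum_in_i\bigl(\log(y_ir_i)-\log y_i\bigr).
\end{equation}
We replace the relators by free variables. Let $H=F*F(z_1,\dots,z_s)$ and
\[
 \xi=b_c\sum_in_i\bigl(\log(y_iz_i)-\log y_i\bigr)\in A_H.
\]

We claim that $\exp\xi\in A_H$. Let $p$ be a prime, and define $N\geq0$ by
$p^N\leq c<p^{N+1}$. For $k<p^N$ the integer $b_c/k$ is divisible by $p$,
so $\xi\in pA_H+\bar\hh^{p^N}$. The $p$th power of the ideal
$\bar\hh^{p^N}$ is zero. Thus, for $j\geq p$,
\[
 \xi^j\in p^{j-p+1}A_H,\qquad
 v_p(j!)\leq\frac{j-1}{p-1}\leq j-p+1,
\]
where $v_p$ is the $p$-adic valuation. For $j<p$ we have $v_p(j!)=0$. So
$\xi^j/j!$ is $p$-integral for all $j$ and $p$, which proves the claim.

Next we show that $\exp\xi=\bar h$ for some $h\in H$. Let
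$\mathfrak h\subseteq A_H\otimes\Q$ be the rational Lie algebra generated
by the logarithms of the free generators. By the
Baker--Campbell--Hausdorff formula, $\exp\mathfrak h$ is a group containing
$\bar H$. In particular $\xi\in\mathfrak h$. Suppose that
$a\in A_H\cap\exp\mathfrak h$ and $a-1\in\bar\hh^k$, with $1\leq k\leq c$.
The degree $k$ term of $a$ is that of $\log a$, which has no terms of lower
degree. It is therefore a rational Lie polynomial with integral associative
expansion, and so it is the degree $k$ term of $\bar y$ for some
$y\in\gamma_k(H)$. Then $a\bar y^{-1}$ satisfies the same assumptions with
$k+1$ in place of $k$. After at most $c$ steps we conclude that
$a\in\bar H$.

Let $\alpha_0,\alpha_1\colon H\to F$ be the retractions with
$\alpha_0(z_i)=1$ and $\alpha_1(z_i)=r_i$. They send $\xi$ to $0$ and, by
\eqref{eq:log-v}, to $(b_c/q)\log v$. Hence $\alpha_0(h)\equiv1$ and
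$\alpha_1(h)\equiv v^{b_c/q}$ modulo $\gamma_{c+1}(F)$. Since $\alpha_0$
and $\alpha_1$ agree modulo $R$, the lemma follows.
\end{proof}

The next lemma truncates the Mahler series \cite{Mahler1958} of a locally
constant approximation to the identity. Such approximations also underlie
the construction of $p$-adic antiderivatives, which goes back to
Dieudonn\'e \cite{Dieudonne1944}. What matters for us is that the degree
bound does not involve $e$.

\begin{lemma}\label{lem:tau}
Let $p$ be a prime, $q=p^N$ with $N\geq1$, and $e=p^k$ with $k\geq0$. There
is a polynomial $\tau_e\in\Q[t]$ of degree less than $3Nq$ such that
$\tau_e(\Z)\subseteq\Z$, $\tau_e(0)=0$ and, for all $t\in\Z$,
\begin{align*}
 \tau_e(t)&\equiv t&&\pmod{\min(e,q)},\\
 \tau_e(t+q)&\equiv\tau_e(t)&&\pmod q,\\
 \tau_e(t+e)&\equiv\tau_e(t)&&\pmod{qe}.
\end{align*}
\end{lemma}

\begin{proof}
Let $s(t)$ be the least nonnegative residue of $t$ modulo $\min(e,q)$. This
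function has periods $q$ and $e$, so it satisfies the three congruences.
With $\nabla f(t)=f(t+1)-f(t)$, Newton's formula reads
\[
 s(t)=\sum_{i\geq1}\lambda_i\binom ti\quad(t\geq0),
 \qquad\lambda_i=(\nabla^is)(0).
\]
On $q$-periodic functions $(1+\nabla)^q=1$, so
$\nabla^q=-\sum_{0<j<q}\binom qj\nabla^j$ is divisible by $p$. Hence
$v_p(\lambda_i)\geq\lfloor i/q\rfloor$.

Let $i\geq3Nq$ and $a=\lfloor i/q\rfloor$. Then
$\lfloor\log_pi\rfloor=N+\lfloor\log_pa\rfloor$. The sequence
$a-\lfloor\log_pa\rfloor$ is nondecreasing, and it is at least $2N$ at
$a=3N$, because $3N<2^{N+1}$. Therefore
\begin{equation}\label{eq:tail}
 v_p(\lambda_i)\geq N+\lfloor\log_pi\rfloor\qquad(i\geq3Nq).
\end{equation}
Put $\tau_e(t)=\sum_{1\leq i<3Nq}\lambda_i\binom ti$. By \eqref{eq:tail},
$\tau_e(t)\equiv s(t)\pmod q$ for $t\geq0$. Moreover,
\[
 \binom{t+e}i-\binom ti
 =\sum_{j=1}^i\frac ej\binom{e-1}{j-1}\binom t{i-j}
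\]
has valuation at least $k-\lfloor\log_pi\rfloor$. Thus each omitted term
changes by a multiple of $qe$ when $t$ is replaced by $t+e$. This proves
the three congruences for $t\geq0$. They hold for all $t$, since an
integer-valued polynomial is periodic modulo every positive integer.
\end{proof}

For a fixed prime $p$ and a group $P$, let
$P_k=P\cap(1+p\Z[P]+\pp^k)$ be the Zassenhaus series. It satisfies
$[P_i,P_j]\subseteq P_{i+j}$ and $P_i^p\subseteq P_{pi}$. The formula of
Jennings and Lazard \cite[Chapters~11 and~12]{DDMS} states that
\begin{equation}\label{eq:jennings}
 P_k=\prod_{ip^j\geq k}\gamma_i(P)^{p^j}.
\end{equation}
In particular, an epimorphism maps each term of this series onto the
corresponding term. For an additive subgroup $M\subseteq\Z[P]$ and a
subgroup $K\subseteq P$, let $M(K-1)$ be the additive span of the elements
$a(g-1)$ with $a\in M$, $g\in K$.

We need a uniform statement of Artin--Rees type. Its proof combines the
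basis of Jennings \cite{Jennings1941} with Lazard's device of giving $p$ a
positive weight \cite{Lazard1965}.

\begin{lemma}\label{lem:artin-rees}
Let $P$ be a finite $p$-group with $P_{\ell+1}=1$, where $\ell\geq1$, and
let $K$ be a subgroup. If $N,d\geq1$ and $m\geq d+\ell+(N-1)p\ell$, then
\[
 \Z[P](K-1)\cap\pp^m\subseteq\bigl(p^N\Z[P]+\pp^d\bigr)(K-1).
\]
\end{lemma}

\begin{proof}
Consider the multiplicative filtration
\[
 E^k=\sum_{a\geq0}p^a\pp^{\,k-ap\ell},
 \qquad\text{where }\pp^j=\Z[P]\text{ for }j\leq0.
\]
If $g\in P_k$, then $g-1\in E^k$. For $k\leq\ell$ this holds because
$p\in E^k$, and for $k>\ell$ because $g=1$.

For each $k$, choose elements of $K\cap P_k$ giving a basis of the image of
$K\cap P_k$ in the $\mathbb F_p$-space $P_k/P_{k+1}$. Extend them by
elements of $P_k$ to a basis of that space, and give all these elements
weight $k$. List the chosen elements as $g_1,\dots,g_s$, with weights
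$w_i\leq\ell$, so that those chosen from $K$ are $g_{s_0+1},\dots,g_s$.
Then $|P|=p^s$ and $|P:K|=p^{s_0}$. Put
\[
 \mu_\alpha=(g_1-1)^{\alpha_1}\cdots(g_s-1)^{\alpha_s}
 \qquad(0\leq\alpha_i<p).
\]
Let $C^k\subseteq E^k$ be the span of the elements $p^a\mu_\alpha$ with
$ap\ell+\sum\alpha_iw_i\geq k$. We show that $C^k=E^k$.

The graded ring $\bigoplus E^k/E^{k+1}$ is generated by the class $\pi$ of
$p$, in degree $p\ell$, and the classes $\xi_i$ of $g_i-1$, in degree
$w_i$. The map $P_k\to E^k/E^{k+1}$, $g\mapsto g-1$, is a homomorphism
killing $P_{k+1}$, so its image is spanned by the $\xi_i$ of degree $k$.
Now $\xi_i\xi_j-\xi_j\xi_i$ is the class of $[g_i,g_j]-1$. Also $\xi_i^p$
is the class of $g_i^p-1$, since
\[
 (g_i-1)^p-(g_i^p-1)\in p\pp\subseteq E^{p\ell+1}\subseteq E^{pw_i+1}.
\]
Both are therefore linear combinations of $\xi_1,\dots,\xi_s$. By induction
on the length of a monomial, the graded ring is spanned by the products
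$\pi^a\xi_1^{\alpha_1}\cdots\xi_s^{\alpha_s}$ with all $\alpha_i<p$. Hence
$E^k=C^k+E^{k'}$ for every $k'>k$. The ideal $\pp$ is nilpotent modulo
$p^k$, so $E^{k'}\subseteq p^k\Z[P]$ for large $k'$. The case $k=0$ shows
in the same way that the $\mu_\alpha$ span $\Z[P]$ modulo $p$. Their
integral span is that of the $p^s$ group elements
$g_1^{\alpha_1}\cdots g_s^{\alpha_s}$, which must therefore exhaust $P$.
So the $\mu_\alpha$ form a $\Z$-basis of $\Z[P]$. Consequently
$p^k\Z[P]\subseteq C^k$, and $E^k=C^k$.

Call $\mu_\alpha$ a $K$-monomial if $\alpha_i\neq0$ for some $i>s_0$. The
$K$-monomials lie in $\Z[P](K-1)$. The other $p^{s_0}$ monomials span the
quotient $\Z[P/K]$, which is free abelian of rank $p^{s_0}$, so they map to
a basis of it. Thus the $K$-monomials form a basis of $\Z[P](K-1)$.

An element of $\Z[P](K-1)\cap\pp^m$ lies in $C^m$. It is therefore an
integral combination of elements $p^a\mu_\alpha$ of weight at least $m$
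with $\mu_\alpha$ a $K$-monomial. Splitting off the last factor of each
monomial shows that it lies in $E^{m-\ell}(K-1)$. The assumption on $m$
gives $E^{m-\ell}\subseteq p^N\Z[P]+\pp^d$.
\end{proof}

\begin{lemma}\label{lem:p-group}
Let $G$ be a finite $p$-group of class at most $c$, where $c\geq2$. Then
$D_m(G)=1$ for $m\geq4c^2\log_2c$.
\end{lemma}

\begin{proof}
Write $G=F/R$ with $F$ free of finite rank, so that
$\gamma_{c+1}(F)\subseteq R$. Let $q=p^N$ be the largest power of $p$ not
exceeding $c$. Since $b_c/q$ is prime to $p$, Lemma~\ref{lem:log} gives
\begin{equation}\label{eq:target}
 F\cap(1+q\rr+\ff^{c+1})\subseteq R.
\end{equation}
If $N=0$, this says that $D_{c+1}(G)=1$, and we are done. Let $N\geq1$ and
put
\[
 \ell=cq/p,\qquad d=3Nqc+1.
\]
Then
\begin{equation}\label{eq:count}
 d+\ell+(N-1)p\ell\leq4Nqc\leq m.
\end{equation}
Write $A=A_F$, and let $I$ and $J$ be the images of $\ff$ and $\rr$ in $A$.
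By \eqref{eq:target}, it suffices to lift every element of $D_m(G)$ to an
element $v\in F$ with $\bar v-1\in qJ$. We do so in three steps.

\emph{Step 1.} Let $T=F_{\ell+1}$, $P=F/T$ and
$\ti=\ker(\Z[F]\to\Z[P])$. By \eqref{eq:jennings}, $P$ is a finite
$p$-group with $P_{\ell+1}=1$. We record two facts:
\begin{gather}
 \bar y-1\in qI\qquad(y\in T),\label{eq:deep}\\
 \rr\cap\ti=\ti(R-1)+\Z[F]\bigl((R\cap T)-1\bigr).\label{eq:intersection}
\end{gather}
For \eqref{eq:deep} it is enough to take $y=g^{p^j}$ with
$g\in\gamma_i(F)$ and $ip^j>\ell$. In
\[
 \bar y-1=\sum_{k\geq1}\binom{p^j}{k}(\bar g-1)^k
\]
only the terms with $ik\leq c$ survive. For these $k<p^{j-N+1}$, so
$v_p\binom{p^j}k\geq j-v_p(k)\geq N$.

Both sides of \eqref{eq:intersection} contain the kernel of
$\Z[F]\to\Z[F/(R\cap T)]$, so we may check it modulo $R\cap T$. Then
$TR=T\times R$, and the group ring is free over $\Z[T]\otimes\Z[R]$. In the
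latter ring, the ideals generated by $T-1$ and by $R-1$ intersect in their
product. This gives \eqref{eq:intersection}.

\emph{Step 2.} The group $I$ is free abelian of finite rank, and
$I/J=\gi/\gi^{c+1}$ is a finite $p$-group. Choose a basis $(a_j)$ of $I$
and powers $e_j$ of $p$ such that $(e_ja_j)$ is a basis of $J$. Using
Lemma~\ref{lem:tau}, define
\[
 \sigma\colon1+I\longrightarrow1+I,\qquad
 \sigma\Bigl(1+\sum_jt_ja_j\Bigr)=1+\sum_j\tau_{e_j}(t_j)a_j.
\]
Then $\sigma(1)=1$, and the three congruences of that lemma become
\begin{gather*}
 \sigma(a)-a\in qI+J,\\
 a-a'\in qI\ \Longrightarrow\ \sigma(a)-\sigma(a')\in qI,\\
 a-a'\in J\ \Longrightarrow\ \sigma(a)-\sigma(a')\in qJ.
\end{gather*}
Let $u\colon\Z[F]\to A$ be the additive map with
\[
 u(y)=\sigma(\bar y^{-1})\,\bar y\qquad(y\in F),
\]
and let $\varepsilon$ be the augmentation. Since $J$ is a two-sided ideal,
the three properties of $\sigma$ give, in the same order,
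\begin{align}
 u(a)&\equiv\varepsilon(a)\pmod{qI+J}&&(a\in\Z[F]),\label{eq:u1}\\
 u(\ti)&\subseteq qI,\label{eq:u2}\\
 u\bigl(a(y-1)\bigr)&\equiv u(a)(\bar y-1)\pmod{qJ}
   &&(a\in\Z[F],\ y\in F,\ \bar y-1\in J).\label{eq:u3}
\end{align}
Here \eqref{eq:u2} also uses \eqref{eq:deep}.

The coordinates of $\bar y$ and of $\bar y^{-1}$ are functions of $y$ of
degree at most $c$. Each coordinate of $u(y)$ is a rational polynomial of
degree at most $3Nq$ in these functions. Hence
\begin{equation}\label{eq:u4}
 u(\ff^d)=0.
\end{equation}

\emph{Step 3.} Let $x\in D_m(G)$. Since $m>\ell$, we have
$x\in G_{\ell+1}$, and \eqref{eq:jennings} provides a lift $w\in T$ of $x$.
Write
\[
 w-1=\rho+h,\qquad\rho\in\rr,\quad h\in\ff^m.
\]
Then $\bar w-1\in J\cap qI$. By \eqref{eq:u3} with $a=1$, and by
\eqref{eq:u4},
\begin{equation}\label{eq:w}
 \bar w-1\equiv u(w-1)=u(\rho)\pmod{qJ}.
\end{equation}

Let $K$ be the image of $R$ in $P$. As $w$ is trivial in $P$, the image of
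$\rho$ in $\Z[P]$ lies in $\Z[P](K-1)\cap\pp^m$. By \eqref{eq:count} we may
apply Lemma~\ref{lem:artin-rees}. Lifting its conclusion to $\Z[F]$ and
using \eqref{eq:intersection}, we obtain
\[
 \rho\in\bigl(q\Z[F]+\ff^d+\ti\bigr)(R-1)+\Z[F]\bigl((R\cap T)-1\bigr).
\]
By \eqref{eq:u2}, \eqref{eq:u3} and \eqref{eq:u4}, the map $u$ sends the
first summand into $qJ$. For the second, observe that
\begin{equation}\label{eq:product}
 (qI+J)(J\cap qI)\subseteq qJ.
\end{equation}
If $r\in R\cap T$, then $\bar r-1\in J\cap qI$. So \eqref{eq:u1},
\eqref{eq:u3} and \eqref{eq:product} give
\[
 u\bigl(a(r-1)\bigr)\equiv\varepsilon(a)(\bar r-1)\pmod{qJ}.
\]
By \eqref{eq:product} again, $y\mapsto\bar y-1$ is a homomorphism from the
group $\{y\in F:\bar y-1\in J\cap qI\}$ to $J/qJ$. This group contains $w$
and $R\cap T$. Hence $u(\rho)\equiv\bar r-1\pmod{qJ}$ for a single
$r\in R\cap T$, and \eqref{eq:w} shows that $v=wr^{-1}$ satisfies
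$\bar v-1\in qJ$. This is the required lift of $x$.
\end{proof}

\begin{proof}[Proof of the main Theorem]
Every lift to $F$ of an element of $D_{c+1}(G)$ lies in $1+\rr+\ff^{c+1}$.
Thus (iii) follows from \eqref{eq:finite} and the case $q=1$ of
Lemma~\ref{lem:log}.

The two forms of (ii) are equivalent by \eqref{eq:finite}. Passing to
$G/\gamma_{c+1}(G)$, we must show that $D_m(G)=1$ when $G$ has class at
most $c$. An expression of $x-1$ as an element of $\gi^m$ involves finitely
many elements of $G$, so we may assume that $G$ is finitely generated. Then
$G$ is residually finite, and its finite quotients are products of
$p$-groups of class at most $c$. By Lemma~\ref{lem:p-group}, $D_m(G)$ has
trivial image in all of them. This proves (ii).

By (ii), $D_\omega(G)\subseteq\gamma_{c+1}(G)$ for every $c$, so
$D_\omega(G)=\gamma_\omega(G)$. Together with Lemma~\ref{lem:omega}, this
is the case $n=\omega$ of (i). The finite case is \eqref{eq:finite}.
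\end{proof}

\section{The Lie-ring case}

For a Lie ring $L$, let $\varpi(L)$ be the augmentation ideal of the
universal enveloping ring $U(L)$. The map $L\to U(L)$ is injective
\cite[Theorem~3.2(ii)]{BartholdiPassi2015}, and one sets
$\delta_n(L)=L\cap\varpi(L)^n$. As before, $\delta_\omega(L)$ and
$\gamma_\omega(L)$ are the intersections of the finite terms. Put
\[
 B_n(L)=\Blim_{\Pres_{\mathrm{Lie}}(L)}\ \frac{F}{[R,R]+\gamma_n(F)}
 \qquad(1\leq n\leq\omega),
\]
the boundary limit being taken over free Lie presentations. For finite $n$,
it is proved in \cite[Section~3]{Mikhailov2026} that $B_n(L)$ is the
subring $\delta_n(L)/\gamma_n(L)$ of the colimit $L/\gamma_n(L)$.

\begin{theorem}\label{thm:lie}
Let $L$ be any Lie ring over $\Z$.
\begin{itemize}
\item[\rm(i)] For every $1\leq n\leq\omega$ there is a natural isomorphism
$B_n(L)\cong\delta_n(L)/\gamma_n(L)$. For $n=\omega$ both sides are zero.
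\item[\rm(ii)] For integers $c\geq2$ and
$m\geq(2c)^{2c\lceil\log_2(2c)\rceil}$, the map $B_m(L)\to B_{c+1}(L)$ is
zero. Equivalently, $\delta_m(L)\subseteq\gamma_{c+1}(L)$.
\item[\rm(iii)] For every $c\geq1$, one has $b_cB_{c+1}(L)=0$.
\end{itemize}
\end{theorem}

For metabelian $L$, part (ii) holds with $m=2c-1$, and for $c\geq4$ no
smaller value works \cite{IMP2026}. As in that paper, we look for an
additive retraction onto $L$. Ours is built from two retractions defined
over $\Q_p$. The logarithm has bounded degree but has denominators, while a
Poincar\'e--Birkhoff--Witt projection is integral but need not have bounded
degree. We pass from the first towards the second in a bounded number of
small steps, truncating each time.

Let $V$ be a Lie algebra over a field of characteristic zero, and form
$U(V)$ over that field. A \emph{chart} is a linear map
$\phi\colon U(V)\to V$ which kills $1$ and is the identity on $V$. Its
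components $\phi_r(a_1,\dots,a_r)=\phi(a_1\cdots a_r)$ satisfy
\begin{equation}\label{eq:chart}
 \phi_r(\dots,a,b,\dots)-\phi_r(\dots,b,a,\dots)
 =\phi_{r-1}(\dots,[a,b],\dots).
\end{equation}
The chart has \emph{degree at most $d$} if $\phi_r=0$ for $r>d$. For
$S\subseteq\{1,\dots,r\}$, let $a_S$ be the product of the $a_i$, $i\in S$,
in increasing order. The iterated coproduct
$\Delta_k\colon U(V)\to U(V)^{\otimes k}$ sends $a_1\cdots a_r$ to the sum
of $a_{S_1}\otimes\dots\otimes a_{S_k}$ over all ordered decompositions of
$\{1,\dots,r\}$ into $k$ possibly empty sets.

The first example is the canonical projection of Solomon
\cite{Solomon1968}, \cite[Chapter~3]{Reutenauer1993}, which is the
logarithm of the identity of $U(V)$ under convolution:
\[
 \eta(a_1\cdots a_r)=\sum_{k=1}^r\frac{(-1)^{k-1}}k
 \sum_{(S_1,\dots,S_k)}a_{S_1}\cdots a_{S_k}.
\]
Here the $S_i$ are nonempty. This expression is the multilinear part of
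$\log(e^{a_1}\cdots e^{a_r})$, so it is a Lie polynomial. After
multiplication by $b_r$ its associative expansion is integral. Hence
\begin{equation}\label{eq:eta}
 b_r\eta_r\ \text{is a multilinear Lie polynomial over }\Z.
\end{equation}

Charts can be changed by formal substitutions. Let $h=(h_k)_{k\geq1}$ be a
sequence of symmetric multilinear maps $V^k\to V$ with $h_1=\mathrm{id}$.
For a chart $\phi$, the map
$h\circ\phi=\sum_k\frac1{k!}h_k\phi^{\otimes k}\Delta_k$ is again a chart,
and
\begin{equation}\label{eq:substitution}
 (h\circ\phi)(a_1\cdots a_r)
 =\sum_{\{S_1,\dots,S_k\}}h_k\bigl(\phi(a_{S_1}),\dots,\phi(a_{S_k})\bigr),
\end{equation}
where the sum runs over the unordered partitions of $\{1,\dots,r\}$ into
nonempty sets.

Given $\phi$, every chart $\zeta$ has the form $h\circ\phi$. Indeed,
suppose that $h_1,\dots,h_{r-1}$ have been chosen so that the charts
$\zeta$ and $(h_1,\dots,h_{r-1},0,\dots)\circ\phi$ have the same first
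$r-1$ components. By \eqref{eq:chart}, the difference of their $r$th
components is symmetric, and we take it as $h_r$.

From now on, fix $c\geq2$ and a prime $p$, and put $\kappa=c-1$. Let
$\Lambda$ be a free nilpotent Lie algebra of class $c$ and finite rank over
the $p$-adic integers $\Z_p$. Let $R$ be an ideal of finite index, and let
$V=\Lambda\otimes_{\Z_p}\Q_p$. Define
\[
 \Lambda_0=\Lambda,\quad R_0=R,\qquad
 \Lambda_{i+1}=[\Lambda_i,\Lambda],\quad R_{i+1}=[R_i,\Lambda].
\]
These vanish for $i>\kappa$. For real $t>0$ and $\alpha$, consider the
lattices
\[
 V_t^\alpha=\sum_{i=0}^{\kappa}p^{\lceil\alpha-it\rceil}\Lambda_i,\qquad
 W_t^\alpha=\sum_{i=0}^{\kappa}p^{\lceil\alpha-it\rceil}R_i.
\]
For a multilinear map $f\colon V^r\to V$, write $|f|_t\geq s$ if
\[
 f(V_t^{\alpha_1},\dots,V_t^{\alpha_r})
 \subseteq V_t^{s+\alpha_1+\dots+\alpha_r}
\]
for all $\alpha_1,\dots,\alpha_r$, and if the same holds with $W$ in place
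of $V$ in the target and in any one argument. This condition is preserved
by sums, by permutations of the arguments and by decreasing $s$. Dividing
$f$ by $p$ lowers $s$ by one, and $|\mathrm{id}|_t\geq0$.

\begin{lemma}\label{lem:size}
The following statements hold.
\begin{itemize}
\item[\rm(a)] If $|f|_t\geq s$ and $|f_i|_t\geq s_i$, then the composite in
disjoint sets of variables satisfies
$|f(f_1,\dots,f_k)|_t\geq s+s_1+\dots+s_k$.
\item[\rm(b)] The bracket satisfies $|[\ ,\ ]|_t\geq t$.
\item[\rm(c)] If $0<t'\leq t$ and $|f|_t\geq s$, then
$|f|_{t'}\geq s-\kappa(t-t')$.
\item[\rm(d)] For each $t>0$ there is a chart $\zeta$ with
$|\zeta_r|_t\geq(r-1)t$ for all $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the definition, and (b) from the inclusions
$[\Lambda_i,\Lambda_j]\subseteq\Lambda_{i+j+1}$ and
$[R_i,\Lambda_j]\subseteq R_{i+j+1}$. For (c), note that
\[
 V_{t'}^\alpha\subseteq V_t^\alpha\subseteq V_{t'}^{\alpha-\kappa(t-t')},
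\]
and likewise for $W$. Apply the first inclusion to the arguments and the
second to the value. Thus the loss does not depend on the number of
arguments.

For (d), the lattices $V_t^\alpha$ decrease with $\alpha$, are
left-continuous in $\alpha$, and satisfy $V_t^{\alpha+1}=pV_t^\alpha$. So
they are the closed balls of an ultrametric norm on $V$, and the same is
true of the $W_t^\alpha$. Any two such norms on a finite-dimensional
$\Q_p$-space have a common orthogonal basis \cite{GoldmanIwahori1963}. In
other words, $V$ has a basis whose coordinate projections
$\pi_j\colon V\to V$ preserve all these lattices, so that
$|\pi_j|_t\geq0$. Order this basis, and let $\zeta$ be the chart which
kills all ordered monomials of length at least two.

We argue by induction on $r$, the case $r=1$ being clear. For $r\geq2$, the
map $\zeta_r$ is the sum of the maps $\zeta_r(\pi_{j_1},\dots,\pi_{j_r})$.
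Such a map is zero if its indices are nondecreasing. By \eqref{eq:chart},
exchanging two adjacent factors changes it by a map of the form
$\zeta_{r-1}(\dots,[\pi_i,\pi_j],\dots)$. By (a), (b) and the induction
hypothesis, this correction satisfies $|\cdot|_t\geq(r-2)t+t$. Sorting the
factors proves (d).
\end{proof}

Put $\beta_t(j)=t\min(j/2,\kappa)$ for $j\geq0$. This function is
nonnegative and subadditive. Call a chart $\phi$ \emph{$t$-admissible} if
\[
 |\phi_r|_t\geq\beta_t(r-1)\qquad(r\geq1).
\]

\begin{lemma}\label{lem:step}
Let $t'=2\kappa t/(2\kappa+1)$. If there is a $t$-admissible chart of
degree at most $d$, then there is a $t'$-admissible chart of degree at most
$2\kappa d$.
\end{lemma}

\begin{proof}
Let $\phi$ be the given chart, take $\zeta$ from Lemma~\ref{lem:size}(d),
and write $\zeta=h\circ\phi$. We first show by induction that
\[
 |h_r|_t\geq\beta_t(r-1).
\]
The map $h_r$ is $\zeta_r$ minus the terms of \eqref{eq:substitution} with
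$k<r$. The bound holds for $\zeta_r$. It holds for each of those terms by
Lemma~\ref{lem:size}(a), since
\[
 \beta_t(k-1)+\sum_{i=1}^k\beta_t(\#S_i-1)\geq\beta_t(r-1).
\]

Now put $\psi=(h_1,\dots,h_{2\kappa},0,\dots)\circ\phi$. By
\eqref{eq:substitution}, this chart has degree at most $2\kappa d$. The
difference $\zeta_r-\psi_r$ consists of the terms with $k>2\kappa$, for
which $|h_k|_t\geq\kappa t$. Hence $|\zeta_r-\psi_r|_t\geq\kappa t$, and
\[
 |\psi_r|_t\geq\min\bigl((r-1)t,\kappa t\bigr).
\]
Since $\kappa(t-t')=t'/2$, Lemma~\ref{lem:size}(c) gives, for $r\geq2$,
\[
 |\psi_r|_{t'}\geq\min\bigl((r-1)t-t'/2,\ \kappa t'\bigr)
 \geq\beta_{t'}(r-1).
\]
For $r=1$ the condition holds because $\psi_1=\mathrm{id}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
For (ii) and (iii) we may assume that $L$ has class at most $c$. We use the
following consequence of the definition of $U(L)$: a sequence of
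multi-additive maps $L^r\to L$ satisfying \eqref{eq:chart} defines an
additive map $\varpi(L)\to L$. If the sequence vanishes for $r>d$, this map
kills $\varpi(L)^{d+1}$.

By \eqref{eq:eta}, the maps $b_c\eta_r$ with $r\leq c$ are Lie polynomials
over $\Z$. They satisfy \eqref{eq:chart} in the free Lie ring, and hence in
$L$. Extend them by zero for $r>c$. The relation for $r=c+1$ holds because
$\gamma_{c+1}(L)=0$. The resulting map $\varpi(L)\to L$ kills
$\varpi(L)^{c+1}$ and restricts to multiplication by $b_c$ on $L$. Thus
$b_c\delta_{c+1}(L)=0$. This argument also applies to $c=1$, and proves
(iii).

We turn to (ii). An element of $\delta_m(L)$ lies in $\delta_m(L_0)$ for
some finitely generated subring $L_0$. The additive group of $L_0$ is
finitely generated, so the quotients $L_0/p^kL_0$ separate its elements. We
may therefore assume that $L$ is finite of $p$-power order, and write
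$L=\Lambda/R$ as above.

The chart $\eta$ on $V$ has degree at most $c$. By \eqref{eq:eta} and
Lemma~\ref{lem:size}(a),(b),
\[
 |\eta_r|_2\geq2(r-1)-v_p(b_r)\geq r-1,
\]
so $\eta$ is $2$-admissible. Put $j=\lceil\log_2(2c)\rceil$ and apply
Lemma~\ref{lem:step} a total of $2\kappa j$ times. Every $2\kappa$ steps
divide $t$ by $(1+\frac1{2\kappa})^{2\kappa}\geq2$. We obtain a
$t$-admissible chart $\phi$ with $t\leq2^{1-j}\leq1/c$, of degree at most
\[
 c(2\kappa)^{2\kappa j}<(2c)^{2cj}\leq m.
\]
Now $\kappa t<1$, so $V_t^0=\Lambda$ and $W_t^0=R$. Since
$|\phi_r|_t\geq0$, each $\phi_r$ maps $\Lambda^r$ into $\Lambda$, and its
value lies in $R$ when one of the arguments does. Hence the $\phi_r$
descend to $L$. They define an additive map $\varpi(L)\to L$ which is the
identity on $L$ and kills $\varpi(L)^m$. Therefore $\delta_m(L)=0$, which
proves (ii).

For an arbitrary Lie ring $L$, part (ii) gives
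$\delta_\omega(L)=\gamma_\omega(L)$. It remains to see that
$B_\omega(L)=0$. Let $L$ act on the abelian Lie ring $\varpi(L)$ by left
multiplication. Then $a\mapsto(0,a)$ and $a\mapsto(a,a)$ are splittings of
$\varpi(L)\rtimes L\to L$, and they agree only at $a=0$. With these two
splittings the proof of Lemma~\ref{lem:omega} applies unchanged. This
completes the proof of (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BartholdiMikhailov2023}
L.~Bartholdi and R.~Mikhailov, \emph{Group and Lie algebra filtrations and
homotopy groups of spheres}, J. Topology \textbf{16} (2023), 822--853.

\bibitem{BartholdiPassi2015}
L.~Bartholdi and I.~B.~S.~Passi, \emph{Lie dimension subrings}, Internat.
J. Algebra Comput. \textbf{25} (2015); arXiv:1308.2118.

\bibitem{Dieudonne1944}
J.~Dieudonn\'e, \emph{Sur les fonctions continues $p$-adiques}, Bull. Sci.
Math. \textbf{68} (1944), 79--95.

\bibitem{DDMS}
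J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic
pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{GoldmanIwahori1963}
O.~Goldman and N.~Iwahori, \emph{The space of $p$-adic norms}, Acta Math.
\textbf{109} (1963), 137--177.

\bibitem{GuptaHalesPassi1984}
N.~D.~Gupta, A.~W.~Hales and I.~B.~S.~Passi, \emph{Dimension subgroups of
metabelian groups}, J. Reine Angew. Math. \textbf{346} (1984), 194--198.

\bibitem{IMP2026}
V.~Ionin, R.~Mikhailov and T.~Petrov, \emph{Dimension subrings of Lie
rings}, arXiv:2610.02042.

\bibitem{Jennings1941}
S.~A.~Jennings, \emph{The structure of the group ring of a $p$-group over a
modular field}, Trans. Amer. Math. Soc. \textbf{50} (1941), 175--185.

\bibitem{Lazard1965}
M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES
\textbf{26} (1965).

\bibitem{MKS}
W.~Magnus, A.~Karrass and D.~Solitar, \emph{Combinatorial group theory},
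Interscience, 1966.

\bibitem{Mahler1958}
K.~Mahler, \emph{An interpolation series for continuous functions of a
$p$-adic variable}, J. Reine Angew. Math. \textbf{199} (1958), 23--34.

\bibitem{Mikhailov2024}
R.~Mikhailov, \emph{Dimension quotients as boundary limits},
arXiv:2405.03979.

\bibitem{Mikhailov2026}
R.~Mikhailov, \emph{Dimension quotients as boundary limits: the general
case}, arXiv:2608.22327.

\bibitem{MikhailovPassi2009}
R.~Mikhailov and I.~B.~S.~Passi, \emph{Lower central and dimension series
of groups}, Lecture Notes in Math. \textbf{1952}, Springer, 2009.

\bibitem{Passi1979}
I.~B.~S.~Passi, \emph{Group rings and their augmentation ideals}, Lecture
Notes in Math. \textbf{715}, Springer, 1979.

\bibitem{Plotkin1973}
B.~I.~Plotkin, \emph{Remarks on stable representations of nilpotent
groups}, Trudy Moskov. Mat. Obshch. \textbf{29} (1973).

\bibitem{Reutenauer1993}
C.~Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.

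\bibitem{Rips1972}
E.~Rips, \emph{On the fourth integer dimension subgroup}, Israel J. Math.
\textbf{12} (1972), 342--346.

\bibitem{Sjogren1979}
J.~A.~Sjogren, \emph{Dimension and lower central subgroups}, J. Pure Appl.
Algebra \textbf{14} (1979), 175--194.

\bibitem{Solomon1968}
L.~Solomon, \emph{On the Poincar\'e--Birkhoff--Witt theorem}, J. Combin.
Theory \textbf{4} (1968), 363--375.

\end{thebibliography}

\end{document}
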